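\documentclass{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Conventions}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Ker}{\mathrm{Ker}\,}
\newcommand{\Ad}{\mathbb A}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}

\numberwithin{equation}{section}

\begin{document}
\title{Norm-one groups of division algebras over function fields have the congruence subgroup property at any two split places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $D$ be a central division algebra over a global function field. Let $S$ be a finite set of at least two places such that $D$ splits at one of them and remains a division algebra at none of them. We prove that every $S$-arithmetic subgroup $\Gamma$ of $\SL_1(D)$ is a congruence subgroup. For quaternion algebras this settles the higher rank case of Serre's congruence subgroup conjecture in positive characteristic. We deduce that, for some finite module $A$, the map $H^2(\hat\Gamma,A)\to H^2(\Gamma,A)$ is not surjective, so that $\Gamma$ is not good in the sense of Serre.
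\end{abstract}

\section{Introduction}

Let $F$ be a global function field, $D$ a central division algebra of degree $n\geq 2$ over $F$, and $G=\SL_1(D)$ the algebraic group of elements of reduced norm one. Take a nonempty set $S$ of places of $F$ and an order $\mathcal O$ in $D$ over the ring of $S$-integers. A subgroup of $G(F)$ is {\it $S$-arithmetic} if it is commensurable with $G(F)\cap\mathcal O$. It is a {\it congruence subgroup} if, in addition, it contains $G(F)\cap(1+\mathfrak a\mathcal O)$ for some nonzero ideal $\mathfrak a$. When $S$ is finite, these groups are cocompact lattices in $\prod_{v\in S}G(F_v)$. The case $n=|S|=2$ gives the cocompact irreducible arithmetic lattices in a product of two groups $\SL_2$ over local fields of positive characteristic.

Serre [\textbf{21}, I.2.6] calls a group $\Gamma$ {\it good} if the map
\begin{equation}\label{compare} H^i(\hat\Gamma,A)\to H^i(\Gamma,A)\end{equation}
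is bijective for every $i$ and every finite module $A$. Lorensen \cite{lorensen} proved that residually finite, solvable, minimax groups are good, and Grunewald, Jaikin-Zapirain and Zalesskii \cite{bianchi} proved the same for the Bianchi groups. For the lattices above, the obstacle to studying (\ref{compare}) is that $\hat\Gamma$ itself has not been identified. This is the congruence subgroup problem. Serre's conjecture \cite{serre70}, combined with the computation of the metaplectic kernel, predicts that all $S$-arithmetic subgroups are congruence subgroups when $G$ is isotropic at each place in $S$ and the sum of the local ranks is at least two.

For groups that are isotropic over the global field, the conjecture has been understood since the work of Raghunathan \cite{raghunathan}. Over a function field the remaining groups are all of type $A$ \cite{harder}, and the inner forms among them are the groups $\SL_1(D)$. The survey \cite[\S3.6]{survey} describes these as inaccessible even for quaternion algebras. The closest earlier results require $S$ to be infinite. Prasad and Rapinchuk \cite{pr} treat sets containing almost all of a generalized arithmetic progression, and Rapinchuk \cite{rapinchuk} treats sets of positive density. We know of no earlier result for a division algebra over a function field and a finite set $S$ of higher rank. Our main result is the following.

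\begin{thmA} Let $S$ be a finite set of at least two places of $F$. Assume that $D$ splits at some place in $S$, and that $D\otimes_FF_v$ is not a division algebra for any $v\in S$. Then every $S$-arithmetic subgroup of $G(F)$ is a congruence subgroup.
\end{thmA}

\noindent There is no restriction on $n$ or on the characteristic. The second assumption is necessary \cite[\S3.1]{survey}, and when $n$ is prime it implies the first. For $n=2$, therefore, the theorem is the whole higher rank case of the conjecture. Together with Serre's theorem on $\SL_2$ \cite{serre70}, it completes that case for groups of type $A_1$ over function fields. For $n\geq 3$ we do not treat sets $S$ that consist of one place or contain no split place, and we do not treat outer forms.

The proof starts from a homomorphism $\rho$ of an $S$-arithmetic group onto a finite group. A split place $\infty\in S$ turns $\rho$ into an \'etale cover of a Drinfeld--Stuhler variety, and a second place $w\in S$ makes this cover equivariant for a Hecke correspondence at $w$. We reduce modulo a third prime $\p$ and show that the cover is then compatible with the Hecke correspondences at $\p$. On the supersingular points this is automatic, because there the correspondences at $\p$ are powers of Frobenius. The main point, proved in Section 2, is that an equivariant isomorphism of covers extends from the finite set of supersingular points to the entire special fibre. It follows that $\rho$ extends when $\p$ is inverted, for almost every $\p$. In Section 4 we combine these extensions and reduce to the known case where $S$ is cofinite.

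The use of the special fibre of a Hecke correspondence to relate covers to $\p$-arithmetic groups is due to Ihara \cite{ihara}, in the case of curves. The one-dimensional step of Proposition 2.2 is a form of Krishnamoorthy's theorem that a correspondence without a core has at most one \'etale clump \cite{krishnamoorthy}. Lemma 2.1 follows a familiar argument from the work of Chai and Oort on Hecke orbits (see \cite{chai}). The commuting local lifts in Proposition 4.3 are in the spirit of \cite{pr}.

Once $\hat\Gamma$ is known, we can return to (\ref{compare}). An argument that Hill \cite{hill} used over number fields gives our last result.

\begin{thmB} Let $S$ be as in Theorem A and $\Gamma$ an $S$-arithmetic subgroup of $G(F)$. Then $H^2(\hat\Gamma,A)\to H^2(\Gamma,A)$ fails to be surjective for some finite module $A$. Hence $\Gamma$ is not good, and some extension of $\Gamma$ with finite kernel is not residually finite.
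\end{thmB}

\begin{notation}{\rm We write $F_v$ for the completion of $F$ at $v$, $O_v$ for its valuation ring, and $D_v$ for $D\otimes_FF_v$. ``Almost all'' means all but finitely many.

We fix a place $\infty$ at which $D$ splits, and let $\Ad$ be the ring of adeles away from $\infty$. By the strong approximation theorem \cite{prasad}, $G(F)$ is dense in $G(\Ad)$.

If $D_v=M_m(\Delta)$ with $\Delta$ a division algebra and $m\geq 2$, then $G(F_v)$ is generated by elementary matrices and has no proper subgroup of finite index. We use these standard facts without further reference.

Throughout, $k$ is an algebraic closure of a finite field. By a point of a $k$-scheme we mean a closed point.}
\end{notation}

\section{Equivariant covers}

In this section $M$ is a projective $k$-scheme and $a,b:M'\to M$ are two finite \'etale surjections. Our aim is a criterion for extending sections of covers that are compatible with $a$ and $b$.

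\begin{definition}{\rm An {\it equivariant scheme} is a finite $M$-scheme $V$ together with an isomorphism $a^\ast V\cong b^\ast V$ over $M'$. Writing $V'$ for this common pullback, we obtain two finite \'etale surjections $\alpha,\beta:V'\to V$. A set $\Sigma$ of points of $V$ is {\it stable} if $\alpha^{-1}(\Sigma)=\beta^{-1}(\Sigma)$. A {\it class} is a minimal nonempty stable set. A nonempty $V$ is {\it indecomposable} if its only stable subsets that are both open and closed are $\emptyset$ and $V$.}
\end{definition}

The classes are those of the equivalence relation generated by $\alpha(y)\sim\beta(y)$ for $y\in V'$. Every equivariant scheme is a finite disjoint union of indecomposable ones. A morphism of equivariant schemes forms cartesian squares with $\alpha$ and with $\beta$. Therefore images and preimages of stable sets are stable, and the image of a class is a class. Since $\alpha$ and $\beta$ are \'etale, reduced stable closed subschemes and normalizations are again equivariant.

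For the rest of the section we assume that $M$ has an ample line bundle $\omega$ and a chain of reduced stable closed subschemes
$$\emptyset=Z_{-1}\subseteq Z_0\subseteq\cdots\subseteq Z_{n-1}=M_{\rm red}$$
with the following two properties.
\vspace{5pt}

(H1) For $0\leq h\leq n-1$, the set $Z_{h-1}$ is the zero set of a section of a positive power of $\omega|_{Z_h}$.
\vspace{5pt}

(H2) Every finite stable subset of $M$ lies in $Z_0$.
\vspace{5pt}

\noindent A projective scheme on which an ample line bundle is trivial is finite, so $Z_0$ is finite. For an equivariant scheme $V$, let $V_h$ be the reduced preimage of $Z_h$.

\begin{lemma} Every nonempty stable closed subset of an equivariant scheme $V$ meets $V_0$.
\end{lemma}

\begin{proof} Let $\Sigma$ be its image in $M$, and take the least $h$ with $\Sigma\cap Z_h\neq\emptyset$. By (H1), a power of $\omega$ is trivial on the closed set $\Sigma\cap Z_h$. This set is therefore finite. It is also stable, so it lies in $Z_0$ by (H2).
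\end{proof}

\begin{proposition} If $V$ is an indecomposable equivariant scheme, then $V_0$ is a single class.
\end{proposition}

\begin{proof} By Lemma 2.1, $V_0$ is nonempty. We argue by induction on $d=\dim V$. If $d=0$, every class is open and closed, and the assertion is clear.

Let $d\geq 1$, and assume first that $V$ is normal, with connected components $V^1,\dots,V^s$. Each component $J$ of $V'$ is mapped onto some $V^i$ by $\alpha$ and onto some $V^j$ by $\beta$; we say that $J$ {\it joins} $V^i$ to $V^j$. Since $V$ is indecomposable, the resulting graph is connected. It follows that every $V^i$ has dimension $d$, that a nonempty stable set meets every $V^i$, and that a stable set containing one $V^i$ is all of $V$.

Suppose that $d=1$, and that $V_0$ contains two distinct classes $\Sigma_1$ and $\Sigma_2$. If $J$ joins $V^i$ to $V^j$, then counting the points of $J$ over $\Sigma_e$ gives
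$$\deg(\alpha|_J)\,|\Sigma_e\cap V^i|=\deg(\beta|_J)\,|\Sigma_e\cap V^j|\qquad(e=1,2).$$
Hence the ratio $|\Sigma_1\cap V^i|/|\Sigma_2\cap V^i|$ is independent of $i$. We can thus choose positive integers $m_1,m_2$ such that the divisor $m_1\Sigma_1-m_2\Sigma_2$ has degree zero on every $V^i$. All $k$-points of a Jacobian have finite order. After multiplying $m_1$ and $m_2$ by a common factor, we may therefore assume that this is the divisor of a rational function $f$.

The functions $\alpha^\ast f$ and $\beta^\ast f$ have the same divisor, so their quotient is locally constant on $V'$. Since $k^\times$ is a torsion group, replacing $f$ by a power gives $\alpha^\ast f=\beta^\ast f$. Now $f$ is nonconstant on each $V^i$, so the fibres of $f:V\to\mathbb P^1$ are finite stable sets. By (H2), they all lie in the finite set $V_0$. This is impossible, and the case $d=1$ follows.

Suppose next that $d\geq 2$, and take the least $h$ with $V_h=V$. Then $h\geq 1$, and $V_{h-1}$ contains no $V^i$. By (H1), $V_{h-1}\cap V^i$ is the support of an effective ample divisor on the normal projective variety $V^i$. It is therefore nonempty and connected \cite[III.7.9]{hartshorne}. A nonempty stable subset of $V_{h-1}$ meets each of these connected sets, so if it is open and closed it equals $V_{h-1}$. Thus $V_{h-1}$ is indecomposable of dimension $d-1$. It contains $V_0$, and the inductive hypothesis applies.

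Finally, let $V$ be any indecomposable equivariant scheme of dimension $d$. Decompose the normalization of $V_{\rm red}$ into indecomposable pieces, and let $\Sigma_1,\dots,\Sigma_t$ be their images in $V$. These are stable closed sets covering $V$, and by what we have proved each $\Sigma_i\cap V_0$ is a class. If $\Sigma_i$ meets $\Sigma_j$, then the two classes coincide by Lemma 2.1. The union of those $\Sigma_i$ that give a fixed class is consequently stable, open and closed. It is therefore all of $V$.
\end{proof}

\begin{corollary} Let $I\to V$ be a finite \'etale morphism of equivariant schemes. If it has a section over $V_0$ whose image is stable, then it has a section over $V$.
\end{corollary}

\begin{proof} We may assume that $V$ is indecomposable. Let $\Sigma$ be the image of the given section, and choose an indecomposable piece $I^\circ$ of $I$ that meets $\Sigma$. By Proposition 2.2, $I^\circ_0$ is a single class, so $I^\circ_0\subseteq\Sigma$. Hence $I^\circ\to V$ has degree at most one over $V_0$. The subsets of $V$ on which this degree is constant are stable, open and closed. The degree is therefore one everywhere, and $I^\circ\to V$ is an isomorphism.
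\end{proof}

\section{Drinfeld--Stuhler varieties}

We now apply Corollary 2.3 to the modular varieties attached to $D$. Let $R$ be the ring of elements of $F$ that are regular away from $\infty$, and let $O_D$ be a maximal $R$-order in $D$. Fix a place $w\neq\infty$ with $O_D\otimes_RO_w=M_m(O_\Delta)$, where $O_\Delta$ is the maximal order of a division algebra and $m\geq 2$. For a uniformizer $\varpi$ of $F_w$, put
$$g={\rm diag}(\varpi,\varpi^{-1},1,\dots,1)\in G(F_w).$$

Let $\tilde K\leq D^\times(\Ad)$ be the principal congruence subgroup attached to $O_D$ and a nonzero ideal of $R$ divisible by $w$. Set $\tilde L=\tilde K\cap g\tilde Kg^{-1}$, and let $K=\prod K_v$ and $L=\prod L_v$ be the intersections of $\tilde K$ and $\tilde L$ with $G(\Ad)$. For a place $v\neq\infty$ we write
$$\Gamma=G(F)\cap K,\qquad \Gamma[v]=G(F)\cap K\,G(F_v).$$

We record three elementary facts. First, $D^\times$ meets every conjugate of $\tilde K$ in a torsion-free subgroup of $G(F)$. Indeed, the reduced norm of an element of the intersection is a constant congruent to $1$ modulo $w$, and an element of finite order in $D^\times$ has order prime to the characteristic. Second, $\Nrd(\tilde L)=\Nrd(\tilde K)$, because $\tilde K_w$ is generated by elementary and diagonal matrices, and the latter commute with $g$. Third, $K_w$ and $g$ generate $G(F_w)$. For the conjugates of $K_w$ by powers of $g$ contain all elementary matrices in the first row and the first column.

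Let $\mathbb C_\infty$ be a completed algebraic closure of $F_\infty$. Drinfeld's space $\Omega$ is the complement in $\mathbb P^{n-1}(\mathbb C_\infty)$ of the $F_\infty$-rational hyperplanes. It is a connected rigid analytic space, acted on by $D_\infty^\times={\rm GL}_n(F_\infty)$. We use the moduli spaces of $\mathcal D$-elliptic sheaves, taken up to shift. Equivalently, these classify {\it Drinfeld--Stuhler modules}, which are certain $n$-dimensional additive group schemes $E$ with an action of $O_D$; see \cite[\S3]{lrs} and \cite{papikian}. The next theorem collects the facts that we need. Part (i) is in \cite[\S\S4--7]{lrs} and part (ii) in \cite[\S4.4]{bs}. For part (iii) see \cite[\S9]{lrs} and \cite{boyer}.

\begin{theorem}{\rm (Laumon, Rapoport and Stuhler; Blum and Stuhler)}
\vspace{5pt}

\noindent (i) Over a nonempty open subscheme of ${\rm Spec}\,R$, the Drinfeld--Stuhler modules with structure of level $\tilde K$ and of level $\tilde L$ are classified by smooth projective schemes $\mathcal M$ and $\mathcal M'$. Translating the level structure by $1$ and by $g$ defines finite \'etale surjections $a,b:\mathcal M'\to\mathcal M$.
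\vspace{5pt}

\noindent (ii) Over $\mathbb C_\infty$ there are rigid analytic isomorphisms
$$\mathcal M\cong D^\times\backslash\bigl(\Omega\times D^\times(\Ad)/\tilde K\bigr),\qquad
\mathcal M'\cong D^\times\backslash\bigl(\Omega\times D^\times(\Ad)/\tilde L\bigr),$$
under which $a(z,h)=(z,h)$ and $b(z,h)=(z,hg)$. The module at $(z,h)$ is $\mathbb C_\infty^n/\Lambda_hz$, where $\Lambda_h\subset D$ is the fractional left $O_D$-ideal determined by $h$.
\vspace{5pt}

\noindent (iii) Let $\p$ be a prime of the above open subscheme at which $D$ splits and the level is trivial. Then $E[\p^\infty]\cong H^n$, where $H$ is a divisible $O_\p$-module of height $n$ whose fibres in characteristic $\p$ have dimension one. At a point over an algebraic closure of $R/\p$, the algebra ${\rm End}(E)\otimes_RF$ is a division algebra. Its dimension over $F$ is less than $n^2$ unless $H$ is connected.
\end{theorem}

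Take $\p$ as in (iii), let $Q=|R/\p|$, and let $k$ be an algebraic closure of $R/\p$. Write $M$ and $M'$ for the fibres of $\mathcal M$ and $\mathcal M'$ over $k$. Let $Z_h\subseteq M$ be the locus where the \'etale part of $H$ has height at most $h$. Thus $Z_{n-1}=M$, and $Z_0$ is the {\it supersingular locus}. The modules $a^\ast E$ and $b^\ast E$ are related by a quasi-isogeny supported at $w$. Hence $a^\ast H\cong b^\ast H$, and every $Z_h$ is stable.

\begin{lemma} For almost all $\p$, the sets $Z_h$ satisfy {\rm (H1)} and {\rm (H2)}.
\end{lemma}

\begin{proof} Let $\lambda$ be the dual of $\det{\rm Lie}(E)$, a line bundle on $\mathcal M$. Each component of $\mathcal M$ over $\mathbb C_\infty$ is the quotient of $\Omega$ by a torsion-free cocompact subgroup of $\SL_n(F_\infty)$. By Theorem 3.1(ii), ${\rm Lie}(E)$ is given there by the equivariant bundle $\mathcal O(1)^n$. So $\lambda$ is given by $\mathcal O(-n)$ and is the canonical bundle. The canonical bundle of such a quotient is ample \cite{mustafin}. As ampleness is an open condition on the base, $\lambda$ is ample on $M$ for almost all $\p$. On $M$ we have $\lambda\cong\omega^n$, where $\omega$ is the dual of ${\rm Lie}(H)$. Hence $\omega$ is ample.

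Over $Z_h$, a uniformizer of $O_\p$ acts on the formal group of $H$ by a power series
$$x\mapsto u\,x^{Q^{n-h}}+\mbox{higher terms}.$$
The coefficient $u$ is a section of $\omega^{Q^{n-h}-1}$, the usual Hasse invariant. It vanishes exactly where the formal group has height greater than $n-h$, that is, on $Z_{h-1}$. This proves (H1).

For (H2), suppose that the point $(E,\eta\tilde K)$ has a finite class, where $\eta$ is a level structure away from $\p$. Put $B={\rm End}(E)\otimes_RF$. The level structure identifies $D_w$ with the commutant of $D$ on the rational $w$-adic Tate module. Let $B_w\subseteq D_w$ be the resulting image of $B\otimes_FF_w$. It is semisimple, since $B$ is a division algebra and $F_w$ is separable over $F$.

Because $K_w$ and $g$ generate $G(F_w)$, the class contains the points $(E,\eta u\tilde K)$ for all $u\in G(F_w)$. If $u$ and $u'$ give the same point, then a self-quasi-isogeny of $E$ carries one level structure to the other, so $u'\in B_w^\times u\tilde K_w$. Hence
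\begin{equation}\label{cocompact} G(F_w)\subseteq B_w^\times\,\Theta\end{equation}
for some compact subset $\Theta$ of $D_w^\times$.

Let $c\in D_w$ centralize $B_w$. By (\ref{cocompact}), the $G(F_w)$-conjugates of $c$ form a bounded set. Conjugation by $g$ is diagonalizable on $D_w$, with eigenvalues that are powers of $\varpi$. It therefore fixes every element whose orbit under $\langle g\rangle$ is bounded. It follows that $c$ commutes with all $G(F_w)$-conjugates of $g$. These generate $G(F_w)$, so $c$ is central. The double centralizer theorem now gives $B_w=D_w$. By Theorem 3.1(iii), $H$ is connected.
\end{proof}

Next we describe the Hecke correspondences at $\p$. Over the localization of $R$ at $\p$, let $\mathcal T$ be the $\mathcal M$-scheme of flags
$$0=H_0\subset H_1\subset\cdots\subset H_{n-1}\subset H[\p],$$
where $H_j$ is a finite locally free strict $O_\p$-submodule of order $Q^j$. This is the usual model with Iwahori level at $\p$. In terms of sheaves it parametrizes the Frobenius-stable flags in a vector bundle of rank $n$, so it is projective over $\mathcal M$. Over an algebraically closed field, a one-dimensional formal group has at most one subgroup scheme of each order. Hence $H[\p]$ has only finitely many submodules, and $\mathcal T$ is finite over $\mathcal M$. Passing to the quotient $E/H_j^n$ defines morphisms
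$$\pi_j:\mathcal T\to\mathcal M\qquad(0\leq j\leq n-1),$$
of which $\pi_0$ is the structure map.

The same construction over $\mathcal M'$ gives a scheme isomorphic to both $a^\ast\mathcal T$ and $b^\ast\mathcal T$, and the maps $\pi_j$ commute with $a$ and $b$. In particular, the fibre $T$ of $\mathcal T$ over $k$ is an equivariant scheme by way of $\pi_0$.

Let $\varphi$ denote the $Q$-power Frobenius endomorphism of $M$, and also that of $M'$. It is a universal homeomorphism that commutes with $a$ and $b$, and it sends $E$ to its quotient by the kernel of Frobenius. At a supersingular point, the only subgroup scheme of $H$ of order $Q^j$ is the kernel of the $j$-th power of Frobenius. Consequently,
\begin{equation}\label{frob} \pi_j=\varphi^j\pi_0\quad\mbox{on } T_0,\end{equation}
and the same identity holds at level $\tilde L$.

Over $\mathbb C_\infty$, a flag amounts to a chain of lattices at $\p$, that is, to a chamber in the building of $G(F_\p)=\SL_n(F_\p)$. Fix a chamber with a vertex stabilized by $K_\p$. Let $\Gamma_0=\Gamma,\Gamma_1,\dots,\Gamma_{n-1}$ be the stabilizers in $\Gamma[\p]$ of its vertices, numbered as in the flag, and let $\Gamma_\ast$ be their intersection. By Theorem 3.1(ii), $\Gamma_\ast\backslash\Omega$ is a component of $\mathcal T$ over $\mathbb C_\infty$. On it, $\pi_j$ is the natural projection onto the component $\Gamma_j\backslash\Omega$ of $\mathcal M$.

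\begin{proposition} Let $\rho:\Gamma[w]\to\Phi$ be a homomorphism to a finite group. For almost all $\p$ there are homomorphisms $\rho_j:\Gamma_j\to\Phi$, $0\leq j\leq n-1$, such that $\rho_0=\rho|_\Gamma$ and every $\rho_j$ agrees with $\rho$ on $\Gamma_\ast$.
\end{proposition}

\begin{proof} By strong approximation, the components of $\mathcal M$ and $\mathcal M'$ over $\mathbb C_\infty$ that contain $\Omega\times\{1\}$ are
$$X=\Gamma\backslash\Omega=\Gamma[w]\backslash\bigl(\Omega\times G(F_w)/K_w\bigr),\qquad X'=\Gamma[w]\backslash\bigl(\Omega\times G(F_w)/L_w\bigr).$$
The components of both schemes are indexed by $F^\times\backslash\Ad^\times/\Nrd(\tilde K)$. Since $\Nrd(g)=1$, we have $a^{-1}(X)=b^{-1}(X)=X'$. Define a $\Phi$-torsor $Y$ to be trivial on the components other than $X$, and on $X$ to be
$$\Gamma[w]\backslash\bigl(\Omega\times G(F_w)/K_w\times\Phi\bigr),$$
where $\Gamma[w]$ acts on $\Phi$ through $\rho$. Both pullbacks of $Y$ to $X'$ are given by the same formula with $L_w$ in place of $K_w$. Thus $a^\ast Y\cong b^\ast Y$.

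As $\mathcal M$ and $\mathcal M'$ are proper, the torsor and this isomorphism are algebraic and are defined over a finite extension of $F$. They therefore extend over almost all primes. Let $\p$ be such a prime to which Lemma 3.2 also applies. Let $W$ be a valuation ring of the algebraic closure $\bar F\subset\mathbb C_\infty$ lying over $\p$. It is henselian with residue field $k$. We now have a torsor $Y$ on $\mathcal M_W$ whose special fibre $\bar Y$ is equivariant.

Pullback along a universal homeomorphism is an equivalence on finite \'etale covers. So there are equivariant $\Phi$-torsors $\bar Y_j$ on $M$ with $(\varphi^j)^\ast\bar Y_j\cong\bar Y$ equivariantly. Consider
$$I_j={\rm Isom}_\Phi(\pi_0^\ast\bar Y,\ \pi_j^\ast\bar Y_j).$$
This is an equivariant scheme, finite and \'etale over $T$. By (\ref{frob}), the two torsors are equivariantly isomorphic over $T_0$. In other words, $I_j$ has a section over $T_0$ with stable image. Corollary 2.3 shows that $\pi_0^\ast\bar Y\cong\pi_j^\ast\bar Y_j$ on the whole of $T$.

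For a proper scheme over a henselian local ring, restriction to the special fibre is an equivalence on finite \'etale covers \cite[Tag 0A48]{stacks}. Applied to $\mathcal M_W$, this lifts $\bar Y_j$ to a torsor $Y_j$. Applied to $\mathcal T_W$, it gives
\begin{equation}\label{lift} \pi_0^\ast Y\cong\pi_j^\ast Y_j.\end{equation}

Extend scalars to $\mathbb C_\infty$ and restrict (\ref{lift}) to $\Gamma_\ast\backslash\Omega$. The left side becomes trivial on $\Omega$. Hence so does the restriction of $Y_j$ to $\Gamma_j\backslash\Omega$. Since $\Omega$ is connected, this restriction is defined by a homomorphism $\rho_j:\Gamma_j\to\Phi$. By (\ref{lift}), the restrictions of $\rho_j$ and $\rho$ to $\Gamma_\ast$ are conjugate in $\Phi$. We replace $\rho_j$ by a suitable conjugate for $j\geq 1$, and take $\rho_0=\rho|_\Gamma$.
\end{proof}

\section{Proof of the main theorem}

The rest of the argument is group theory. We keep the notation of Section 3, and begin by assembling the homomorphisms $\rho_j$.

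\begin{proposition} Let $\rho:\Gamma[w]\to\Phi$ be an epimorphism onto a finite group. Then $\rho|_\Gamma$ extends to a homomorphism $\Gamma[\p]\to\Phi$ for almost all $\p$.
\end{proposition}

\begin{proof} The closure of $\Ker\rho$ in $G(F_w)$ has finite index, so it is $G(F_w)$. Hence $\Gamma[w]=\Gamma\cdot\Ker\rho$ and $\rho(\Gamma)=\Phi$.

Take $\p$ as in Proposition 3.3, with $Q>3$ and $|{\rm PSL}_n(\mathbb F_Q)|>|\Phi|$. For $e\geq 1$, let $\Gamma(\p^e)$ be the kernel of the epimorphism $\Gamma\to\SL_n(R/\p^e)$. The latter group is perfect, and its quotient by its solvable radical is the simple group ${\rm PSL}_n(\mathbb F_Q)$. So each of its nontrivial quotients is larger than $\Phi$. It follows that $\rho(\Gamma(\p^e))=\Phi$ for every $e$.

We claim that $\rho_i$ and $\rho_j$ agree on $\Gamma_{ij}=\Gamma_i\cap\Gamma_j$. Let $N$ be the core of $\Gamma_\ast$ in $\Gamma_{ij}$. It contains some $\Gamma(\p^e)$, so $\rho(N)=\Phi$. For $\gamma\in\Gamma_{ij}$, the elements $\rho_i(\gamma)$ and $\rho_j(\gamma)$ therefore induce the same inner automorphism of $\Phi$. Thus $\zeta(\gamma)=\rho_i(\gamma)\rho_j(\gamma)^{-1}$ defines a homomorphism from $\Gamma_{ij}$ to the centre of $\Phi$, which is trivial on $\Gamma_\ast$.

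By strong approximation, the closures of $\Gamma_\ast$ and $\Gamma_{ij}$ in $\SL_n(F_\p)$ are an Iwahori subgroup and a parahoric subgroup. The closure of $\Ker\zeta$ contains the first and is normal in the second. Every subgroup containing an Iwahori subgroup is its own normalizer, so $\Ker\zeta$ is dense in the parahoric subgroup. Hence $\Gamma_{ij}=\Gamma_\ast\cdot\Ker\zeta=\Ker\zeta$, proving the claim.

The group $\Gamma[\p]$ is dense in $\SL_n(F_\p)$, so it acts on the building with a chamber as strict fundamental domain. The building is simply connected. Therefore $\Gamma[\p]$ is the product of the groups $\Gamma_j$ amalgamated along their intersections \cite{soule}, and the $\rho_j$ define the required homomorphism.
\end{proof}

We shall use the following case of the congruence subgroup problem.

\begin{theorem}{\rm (Prasad and Rapinchuk \cite{pr})} Let $\Sigma$ be a set that contains almost all places of $F$, but no place $v$ for which $D_v$ is a division algebra. Then every $\Sigma$-arithmetic subgroup of $G(F)$ is a congruence subgroup.
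\end{theorem}

\noindent In \cite{pr} this is stated for groups that satisfy the Margulis--Platonov conjecture. That conjecture holds for $\SL_1(D)$, its proof having been completed by Segev and Seitz; see \cite[\S3.5]{survey}. The preprint \cite{openai} treats all groups over function fields.

\begin{proposition} Let $\rho:\Gamma\to\Phi$ be a homomorphism to a finite group. If $\rho$ extends to $\Gamma[\p]$ for almost all $\p$, then $\Ker\rho$ contains $G(F)\cap K'$ for some open subgroup $K'$ of $K$.
\end{proposition}

\begin{proof} Let $\hat G$ be the completion of $G(F)$ for the topology in which the subgroups of finite index in $\Gamma$ form a basis at the identity. There is a continuous open epimorphism $\kappa:\hat G\to G(\Ad)$ with profinite kernel $C$, and $\kappa^{-1}(K)=\hat\Gamma$; see \cite[\S\S2.2, 3.4]{survey}. Let $\hat\rho:\hat\Gamma\to\Phi$ be the continuous extension of $\rho$, and put $N=C\cap\Ker\hat\rho$.

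The group $\kappa(\Ker\hat\rho)$ is open in $K$, so it contains an open subgroup of the form $J=\prod J_v$. Let $P$ be the set of primes $\p$ such that $D$ splits at $\p$, $J_\p=K_\p$, and $\rho$ extends to $\Gamma[\p]$. Then $P$ contains almost all primes. For $\p\in P$ put $U_\p=J\,G(F_\p)$, and let $U$ be the subgroup of $G(\Ad)$ generated by all the $U_\p$.

An extension of $\rho$ to $\Gamma[\p]$ has open kernel. It thus induces a continuous homomorphism $\hat\rho_\p:\kappa^{-1}(U_\p)\to\Phi$ that agrees with $\hat\rho$ on $\kappa^{-1}(J)$. In particular, $N=C\cap\Ker\hat\rho_\p$ is normal in each $\kappa^{-1}(U_\p)$, and hence in $\kappa^{-1}(U)$. Writing $\mathcal E=\kappa^{-1}(U)/N$, we obtain an extension with finite kernel
\begin{equation}\label{ext} 1\to C/N\to\mathcal E\to U\to 1.\end{equation}

We show that (\ref{ext}) is a direct product. The group $(\Ker\hat\rho_\p)/N$ maps injectively to $U_\p$. Its image contains $J$ and has finite index, so it is all of $U_\p$. The inverse maps are homomorphic sections $\sigma_\p:U_\p\to\mathcal E$, and they all restrict to the same section $\sigma_0$ on $J$. The groups $\sigma_\p(U_\p)$ and $C/N$ normalize each other and intersect trivially, so they commute.

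Let $\p,\q\in P$ be distinct, and fix $y\in G(F_\q)$. For $x\in G(F_\p)$, the commutator $[\sigma_\p(x),\sigma_\q(y)]$ lies in $C/N$. As $\sigma_\p(U_\p)$ centralizes $C/N$, this commutator is a homomorphism in the variable $x$. It is trivial because $C/N$ is finite.

Every element of $U$ can be written as $x\prod_{\p\in P_0}x_\p$, where $P_0\subset P$ is finite, $x_\p\in G(F_\p)$, and $x\in J$ has trivial components at $P_0$. By the preceding paragraph, the formula
$$\sigma\Bigl(x\prod_{\p\in P_0}x_\p\Bigr)=\sigma_0(x)\prod_{\p\in P_0}\sigma_\p(x_\p)$$
is independent of $P_0$ and defines a homomorphic section of (\ref{ext}). Its image centralizes $C/N$. Hence $\mathcal E=\sigma(U)\times C/N$.

Let $\Lambda$ consist of the elements of $G(F)\cap U$ whose images in $\mathcal E$ lie in $\sigma(U)$. It has finite index in $G(F)\cap U$, so it is $(P\cup\{\infty\})$-arithmetic. By Theorem 4.2, $\Lambda$ contains $G(F)\cap U'$ for some open subgroup $U'$ of $U$. Put $K'=J\cap U'$. The image in $\mathcal E$ of $G(F)\cap K'$ lies in $\sigma_0(J)$, which is contained in $(\Ker\hat\rho)/N$. Therefore $G(F)\cap K'\leq\Ker\rho$.
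\end{proof}

\begin{proof}[Proof of Theorem A] Choose $\infty\in S$ at which $D$ splits, and a second place $w\in S$. Put $G_S=\prod_{v\in S\setminus\{\infty\}}G(F_v)$. With $K$ as in Section 3, the group $\Gamma_S=G(F)\cap K\,G_S$ is $S$-arithmetic. It suffices to prove that every normal subgroup $\Lambda$ of finite index in $\Gamma_S$ is a congruence subgroup.

Apply Propositions 4.1 and 4.3 to the epimorphism $\Gamma[w]\to\Gamma[w]/(\Lambda\cap\Gamma[w])$. They show that $\Lambda$ contains $G(F)\cap K'$ for some open $K'\leq K$. Let $U$ be the closure of $\Lambda$ in $G(\Ad)$. By strong approximation $U$ contains $K'$, so $U=\Lambda K'$ and $G(F)\cap U=\Lambda$. Moreover, $U$ has finite index in $K\,G_S$, and therefore contains $G_S$. Thus $\Lambda$ contains $G(F)\cap K'G_S$, which is defined by congruence conditions outside $S$.
\end{proof}

It remains to compare the cohomology of these groups with that of their completions. From here on $\Gamma$ denotes an arbitrary $S$-arithmetic subgroup.

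\begin{proof}[Proof of Theorem B] By Theorem A and strong approximation, $\hat\Gamma$ is a compact open subgroup of the group of adelic points of $G$ away from $S$. Hence it has the product of the groups $\SL_n(O_\p)$, taken over almost all $\p$, as a direct factor.

Let $\ell$ be a prime other than the characteristic. There are infinitely many $\p$ for which the order $Q$ of the residue field is congruent to $1$ modulo $\ell$. For such a $\p$, let $Z\leq\SL_n(\mathbb F_Q)$ be generated by ${\rm diag}(\xi,\xi^{-1},1,\dots,1)$, where $\xi$ has order $\ell$. The Brauer lift of the natural representation of $\SL_n(\mathbb F_Q)$ is a virtual complex representation. On $Z$ it equals $\theta+\theta^{-1}+(n-2)$ for a faithful character $\theta$. Its second Chern class therefore restricts to $-c_1(\theta)^2$, which generates $H^4(Z,\mathbb Z)\cong\mathbb Z/\ell$. So $H^4(\SL_n(\mathbb F_Q),\mathbb Z)$ has an element of order $\ell$, and the Bockstein sequence gives
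$$H^3(\SL_n(O_\p),\mathbb Z/\ell)\cong H^3(\SL_n(\mathbb F_Q),\mathbb Z/\ell)\neq 0.$$
It follows that $H^3(\hat\Gamma,\mathbb Z/\ell)$ is infinite.

On the other hand, $\Gamma$ acts properly and cocompactly on a product of buildings, so $H^3(\Gamma,\mathbb Z/\ell)$ is finite. Thus (\ref{compare}) is not injective for $i=3$ and $A=\mathbb Z/\ell$. By \cite[I.2.6, Exercise 1]{serre}, surjectivity of (\ref{compare}) for all $i\leq 2$ and all finite $A$ implies injectivity for $i=3$. The map is always bijective for $i\leq 1$. Hence it is not surjective for $i=2$ and some finite $A$.

Finally, take an extension of $\Gamma$ with kernel $A$ whose class is outside the image. If the extension were residually finite, its profinite completion would be an extension of $\hat\Gamma$ with kernel $A$ inducing that class. So it is not residually finite.
\end{proof}

For quaternion algebras this decides exactly which of the lattices are good.

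\begin{corollary} Let $D$ be a quaternion division algebra over $F$, and $S$ a nonempty finite set of places at which $D$ splits. An $S$-arithmetic subgroup of $\SL_1(D)$ is good if and only if $|S|=1$.
\end{corollary}

\begin{proof} If $|S|=1$, the group acts properly and cocompactly on a tree. It is then finitely generated and virtually free, and so it is good \cite[I.2.6, Exercise 2]{serre}. If $|S|\geq 2$, Theorem B applies.
\end{proof}

\end{document}
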